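\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Os}{\mathcal{O}^*}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\re}{\mathop{\rm Re}}

\title{The lifetime of splitting integrators for chaotic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how a symplectic splitting integrator behaves after the time interval covered by backward error analysis has elapsed. For a family of analytic mechanical systems on negatively curved surfaces and a random initial condition, we prove that the scaled numerical energy converges, as the stepsize $h$ tends to zero, to a diffusion process that explodes in finite time. The energy stays within $\Oh(h)$ of its initial value until a random lifetime and then runs away upwards. The lifetime, divided by an explicit scale $Kh^{-2}\exp(4\pi\tau/h)$, has the limit distribution function $\exp(-1/t)$. The integrator enters only through its one-letter word coefficient at the first numerical resonance.
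\end{abstract}

\noindent{\bf Keywords and sentences:} Splitting algorithms, modified Hamiltonians, numerical resonances, energy drift, exponentially small terms, Anosov flows, diffusion limits.

\section{Introduction}

In this paper we describe the way in which a symplectic splitting integrator eventually loses track of the energy. For a class of analytic chaotic systems, we identify the process followed by the numerical energy as $h\to0$ and find the distribution of the time at which conservation breaks down.

Modified Hamiltonians are the standard explanation of the good long-time behaviour of symplectic methods. For splitting methods they are conveniently written as word series. Murua and Sanz-Serna \cite{mss} used that formalism for perturbed integrable problems and showed that the obstructions to a modified system are the {\em numerical resonances}, where a frequency of the motion is a nonzero multiple of $2\pi/h$. They avoid the resonances by choosing $h$. A chaotic motion has a continuous range of frequencies, so no such choice exists. What is then known is that, for analytic problems, a truncated modified Hamiltonian changes by an exponentially small amount per step \cite{neishtadt}, \cite{bg}, \cite{hl}, \cite[Chapter IX]{hlw}. This guarantees near conservation for times $\exp(c/h)$, and says nothing of the cumulative effect of the neglected terms.

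That effect has been measured in experiments \cite{bf}, \cite{esd}, \cite{mn}. In particular, Moan and Niesen \cite{mn} observed the same exponential rate for splitting methods of different orders. On the theoretical side, Gelfreich and Turaev \cite{gt} proved that generic analytic periodic perturbations of a chaotic system have some orbits with drifting energy; their theorem does not concern the speed of the drift or the behaviour of typical orbits. Diffusion limits for the slow variables of chaotic systems are due to Dolgopyat \cite{d05} and, for weakly coupled geodesic flows, to Dolgopyat and Liverani \cite{dl}. In those works a fixed perturbation is multiplied by a small parameter. For an integrator, the perturbation is exponentially small and not given in advance, it oscillates on the scale $h$, and both its size and the unperturbed flow change with $h$ and with the energy. We are not aware of a published limit theorem for the energy of a deterministic symplectic integrator on this time scale.

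The paper is organized as follows.

Section~\ref{s:life} presents the problem and the main result, Theorem~\ref{th:main}. The loss of energy conservation turns out not to be a steady drift. The energy first performs a random walk of amplitude $\Oh(h)$. Because the steps of the walk grow exponentially with the energy, an upward excursion eventually triggers a runaway.

In Section~\ref{s:mod} we construct a modified Hamiltonian whose defect is known asymptotically. The principle that such defects are governed by singularities in complex time is classical \cite[\S51]{ll}; see \cite{bf} for its use with integrators.

Section~\ref{s:diff} shows that the modified energy obeys a diffusion equation, computes the diffusion coefficient and deduces Theorem~\ref{th:main}. Here we use Dolgopyat's standard pairs \cite{d05}.

Section~\ref{s:tech} contains the remaining proofs.

\section{The lifetime of an integrator}
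\label{s:life}

\subsection{The problem}

Let $M$ be a closed, connected, orientable, analytic surface of negative curvature and area $|M|$. We consider on $T^*M$ the Hamiltonian
\begin{equation}\label{eq:H}
H=\tfrac12|p|^2+V(q),\qquad V=\eta\Big(U+(\sigma^2+Q)^{3/2}\Big).
\end{equation}
Here $U$ is any real analytic function. The function $Q\ge0$ is analytic and vanishes only at a point $q_0$, where, in normal coordinates,
$$
Q=(q^1)^2+\mu(q^2)^2+\Oh(|q|^3),\qquad 0<\mu<1 .
$$
For $\sigma>0$ the potential is analytic on $M$. The parameter $\sigma$ measures the distance to its nearest complex singularities.

We fix a compact interval of energies $I\subset(0,\infty)$. The $C^2$ norm of $V$ is $\Oh(\eta)$ uniformly in $\sigma\le1$. For $|\eta|$ small, the Jacobi metrics $(E-V)|dq|^2$, $E\in I$, therefore have negative curvature and the flow on each level $\{H=E\}$ is Anosov. The Liouville volume of each level is $2\pi|M|$.

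\subsection{Complex singular times}

A {\em passage} of a trajectory near $q_0$ is labelled by $z=(b,\alpha,E)$, where $b$ is the signed distance of closest approach, $\alpha$ the direction of motion and $E$ the energy. Time is measured from the closest approach. We choose $0<r_0\ll R\ll1$, independently of $\eta$ and $\sigma$, so that $(t,z)$ are coordinates on the {\em box} $|t|\le R$, $|b|\le4r_0$. The passages of a given energy carry the symplectic area element $dS$. We write $v=\sqrt{2(E-V(q_0))}$.

\begin{lemma}\label{lem:sing}
Let $|\eta|$ and $\sigma$ be small. There are $c_1\in(0,1/2)$ and a set $\mathcal N$ of passages, made of two discs for each $E\in I$, with the following properties.
\begin{enumerate}
\item For $z\in\mathcal N$ there is a time $t_*(z)$, $\im t_*>0$, such that the solution is holomorphic for $|\re t|\le R$, $|\im t|\le\im t_*$, except at $t_*$ and $\bar t_*$. Near $t_*$,
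$\sigma^2+Q(q(t))=w(t-t_*)+\Oh(|t-t_*|^2)$ with $w=w(z)\ne0$.
\item For fixed $E$, $\im t_*$ attains its minimum $\tau(E)$ at exactly two points $z_\pm(E)$. They are nondegenerate and are exchanged by time reversal.
\item For $z\notin\mathcal N$, the solution is holomorphic and $\sigma^2+Q\ne0$ for $|\re t|\le R$, $|\im t|\le(1+c_1)\tau(E)$.
\end{enumerate}
Let $\Lambda(E)$ be the determinant of the Hessian of $\im t_*$ at $z_\pm$, in canonical coordinates for $dS$, and put $|w(E)|=|w(z_\pm)|$. Up to factors $1+\Oh(\sigma)$,
\begin{equation}\label{eq:small}
\tau=\frac\sigma v,\qquad \tau'=-\frac{\sigma}{v^3},\qquad |w|=2\sigma v,\qquad \Lambda=\frac{\mu(1-\mu)}{v^4}.
\end{equation}
\end{lemma}

\begin{proof}
Continue the solution vertically from a real time, over a distance $\Oh(\sigma)$. The force stays bounded. If the real point is at distance $d$ from $q_0$, then $Q\ge cd^2$ there, and $Q$ changes by $\Oh(\sigma d+\sigma^2)$. Zeros of $\sigma^2+Q$ thus require $d=\Oh(\sigma)$.

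In that region we divide $q$ and $t$ by $\sigma$. The motion becomes an $\Oh(\sigma)$ perturbation of free motion in the plane, for which the two zeros are simple and
\begin{equation}\label{eq:free}
\im t_*=\frac{\sqrt{\sigma^2+\mu b^2/m(\alpha)}}{v\sqrt{m(\alpha)}},\qquad m(\alpha)=\cos^2\alpha+\mu\sin^2\alpha .
\end{equation}
Near a zero, take $(1+Q/\sigma^2)^{1/2}$ as the independent variable. The scaled equations are then holomorphic, also in $\eta$ and $\sigma$. Hence $t_*/\sigma$ is analytic in $(b/\sigma,\alpha,E,\eta,\sigma)$, including at $\sigma=0$. The function (\ref{eq:free}) has nondegenerate minima at $b=0$, $\alpha=0,\pi$, and $dS=v\,db\,d\alpha$ to leading order. The lemma follows, with $\mathcal N=\{\im t_*<(1+2c_1)\tau\}$ and $c_1$ small.
\end{proof}

We call the trajectory through $z_+(E)$ the {\em critical trajectory}.

\subsection{The integrators}

We integrate (\ref{eq:H}) with a splitting method $x_{n+1}=\psi(x_n)$,
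\begin{equation}\label{eq:split}
\psi=\phi^{(V)}_{b_rh}\circ\phi^{(T)}_{a_rh}\circ\cdots\circ\phi^{(V)}_{b_1h}\circ\phi^{(T)}_{a_1h},
\end{equation}
with real coefficients and {\em order at least two}. Here $\phi^{(T)}$ is the geodesic flow and $\phi^{(V)}$ is the flow of $V$. With $c_j=a_1+\cdots+a_j$, we set
$$
\beta=\sum_{j=1}^r b_j\exp(2\pi ic_j).
$$
This is the scaled one-letter word coefficient $\widetilde A_{\bf k}(h)$ of \cite{mss} at the first numerical resonance, where the corresponding coefficient of the exact flow vanishes. For Strang's splitting, which is the St\"ormer--Verlet method on $M$, $|\beta|=1$.

\subsection{The main result}

\begin{theorem}\label{th:main}
There are $\eta_0,\sigma_0>0$ such that the following holds for $0<|\eta|\le\eta_0$ and $0<\sigma\le\sigma_0$. Assume that $\beta\neq0$, that $E_0<E_1$ are interior points of $I$ and that the critical trajectory of energy $E_0$ is not periodic. Draw $x_0$ from any fixed probability distribution on $\{H=E_0\}$ that is absolutely continuous with respect to the Liouville measure. Define the lifetime
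$$
\mathcal T=\min\{nh: H(x_n)\ge E_1\}
$$
and, with $\tau$, $\tau'$, $w$, $\Lambda$ evaluated at $E_0$, the time scale
\begin{equation}\label{eq:Th}
T_h=\frac{4\pi|M|\sqrt\Lambda}{9\,\eta^2|\beta|^2|w|^3(\tau')^2}\;\frac{1}{h^2}\,\exp\Big(\frac{4\pi\tau}{h}\Big).
\end{equation}
Then:
\begin{enumerate}
\item For every $t>0$,
$$
\lim_{h\to0}{\rm Prob}\,(\mathcal T\le t\,T_h)=\exp(-1/t).
$$
\item With $n(t)=\lfloor\min(tT_h,\mathcal T)/h\rfloor$, the process
$$
Y_h(t)=\exp\Big(-\frac{4\pi|\tau'|}{h}\big(H(x_{n(t)})-E_0\big)\Big)
$$
converges in distribution, uniformly on bounded time intervals, to the solution of $dY=\sqrt{2Y}\,dW$, $Y(0)=1$, absorbed at $0$. Here $W$ is a Brownian motion. Jointly with this, $\mathcal T/T_h$ converges to the absorption time.
\end{enumerate}
\end{theorem}

The initial condition is the only source of randomness, and $h$ tends to zero through all positive values.

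Note that the limit does not depend on $E_1$. Almost the whole lifetime is spent within $\Oh(h)$ of $E_0$, and the subsequent climb to $E_1$ takes a negligible fraction of it. With probability tending to one, the energy never decreases by a fixed amount before time $\mathcal T$. The limit law has median $1/\log2$ and infinite mean.

\begin{example}\em For Strang's splitting, (\ref{eq:small}) shows that the constant in front of $h^{-2}\exp(4\pi\tau/h)$ in (\ref{eq:Th}) is
$$
\frac{\pi|M|\sqrt{\mu(1-\mu)}\;v}{18\,\eta^2\sigma^5}\,\big(1+\Oh(\sigma)\big).
$$
For any other method with $\beta\ne0$, whatever its order, this is divided by $|\beta|^2$. $\Box$
\end{example}

\begin{remark} The hypothesis on the critical trajectory.\ \em Suppose that the geodesic through $q_0$ along the $q^1$-axis is not closed; this excludes countably many directions. Then, for given $E_0$, the hypothesis holds for almost all $(\eta,\sigma)$. Indeed, the periodic orbits form countably many families, one for each free homotopy class, and their periods are analytic in $(\eta,\sigma)$, as is $z_+$. If $z_+$ belonged to one family on a set of parameters of positive measure, it would do so identically. Setting $\eta=0$ and letting $\sigma\to0$ gives a contradiction.
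\end{remark}

\begin{remark} Scope.\ \em The proof uses uniform hyperbolicity and the mildness of the singularity in (\ref{eq:H}). Systems with mixed phase space, potentials with poles and methods with $\beta=0$ are not covered.
\end{remark}

\section{Modified Hamiltonians}
\label{s:mod}

From now on $h$ is small and
$$
\omega=2\pi/h,\qquad \eps=\eps(E)=\exp(-\omega\tau(E)).
$$
Constants $c,C$ are independent of $h$ and $E$. We write $\Os(a)$ for a quantity bounded by $Ch^{-C}a$. For a function, it is understood that each derivative satisfies such a bound and that $\eps$ is evaluated at the energy of the point. Changing $E$ by $\Oh(h)$ only alters $\eps$ by a bounded factor.

We use the following theorem of backward error analysis \cite{bg}, \cite{hl}, \cite[Chapter IX]{hlw}. Where $H$ is holomorphic and bounded, a suitable truncation $\Ht$ of the modified Hamiltonian satisfies, on a smaller complex domain,
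\begin{equation}\label{eq:bea}
\Ht=H+\Oh(h^2),\qquad \psi=\phi_h^{\Ht}+\Oh\big(\exp(-c_0/h)\big).
\end{equation}
The terms of $\Ht$ are iterated Poisson brackets, so they do not depend on coordinates. We apply (\ref{eq:bea}) only at distance at least $r_0$ from $q_0$, where $c_0$ may be chosen independently of $\sigma$. We take $\sigma_0$ so small that $\exp(-c_0/h)\le\eps^4$.

The part of the box with $t\le-R/2$ will be called the {\em entrance} and that with $t\ge R/2$ the {\em exit}. On the entrance we replace $(t,z)$ by flow-box coordinates for $\Ht$; the change is $\Oh(h^2)$. The modified energy gained in a passage is the function on the entrance
\begin{equation}\label{eq:kappa}
\kappa=\Ht\circ\psi^k-\Ht,\qquad kh\approx3R/2 .
\end{equation}
Let $\chi$ be a smooth cutoff supported in the box, equal to $1$ for $|t|\le R/2$, $|b|\le2r_0$, and nondecreasing in $t$ on the entrance.

\begin{theorem}\label{th:mod}
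There is a smooth function $\Hh$, defined near $H^{-1}(I)$ and equal to $H+\Oh(h^2)$ in every $C^k$ norm, whose flow $\phi_t$ satisfies $\psi=\phi_h+\Os(\eps)$. The increment $g_1=\Hh\circ\psi-\Hh$ equals $(\chi\circ\psi-\chi)\kappa+\Os(\eps^2)$ on the entrance and $\Os(\eps^2)$ elsewhere. Moreover
\begin{equation}\label{eq:fourier}
\kappa=2\re\big(\kappa_1(z)e^{-i\omega t}\big)+\Os(\eps^{1+c_1}),
\end{equation}
where $\kappa_1=0$ for $z\notin\mathcal N$ and, uniformly for $z\in\mathcal N$,
\begin{equation}\label{eq:kick}
|\kappa_1(z)|=\big(1+o(1)\big)\frac{3\sqrt\pi}{2}\,|\eta|\,|\beta|\,|w(z)|^{3/2}\,\omega^{-3/2}\exp\big(-\omega\im t_*(z)\big).
\end{equation}
(The remainder in (\ref{eq:fourier}) is only estimated in the maximum norm.)
\end{theorem}

The proof is given in Section~\ref{ss:mod}. Each passage thus produces a kick, whose sign depends on the position of the passage relative to the time grid.

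\section{Diffusion of the modified energy}
\label{s:diff}

\subsection{Standard pairs}

Fix a large bounded time $t_0=n_0h$, with $n_0$ an integer, and put
$$
F=\psi^{n_0},\qquad \phi=\phi_{t_0},\qquad g=\Hh\circ F-\Hh=\Os(\eps).
$$
We denote by $\Omega(E)=2\pi|M|+\Oh(h^2)$ the Liouville volume of $\{\Hh=E\}$ and by $\langle A\rangle(E)$ the average of $A$ on that level. We set $A^\circ=A-\langle A\rangle\circ\Hh$.

Let $E^u$ be the strong unstable line field of $\phi_t$ on the levels. On the quotient of the four-dimensional tangent space by $E^u$, $D\phi_t$ grows at most linearly for $t\ge 0$: it is bounded on the vectors tangent to the level, and it preserves $d\Hh$. Consequently $E^u$ has an invariant complement $E^{cs}$ with at most linear growth, and there is a narrow cone field around $E^u$ that is invariant and expanded under $\phi$ and $F$.

A {\em standard pair} $\ell$ is a curve tangent to the cone, of length between $1$ and $2$, together with a probability density on it. The curve is required to obey a fixed $C^4$ bound and the logarithm of the density a fixed $C^2$ bound. Expectation is denoted by $\Ex_\ell$. With a suitable metric and suitable bounds, the image of a standard pair under $\phi$ or $F$ may be cut into standard pairs. The restriction of a pair to an arc of length $\delta$ may be cut in this way after $\Oh(\log(1/\delta))$ iterations. These are the usual distortion estimates \cite{d05}; they are uniform because $F$ and $\phi$ converge in every $C^k$ norm as $h\to0$.

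\subsection{The diffusion equation}

Let $L=\lfloor h^{-40}\rfloor$, $L_1=\lfloor h^{-6}\rfloor$ and
\begin{equation}\label{eq:D}
D_h=\frac1{2t_0}\sum_{|j|\le L_1}\big\langle g^\circ\,(g^\circ\circ\phi^j)\big\rangle,\qquad
\mathcal L_hf=\frac1\Omega\big(\Omega D_hf'\big)' .
\end{equation}

\begin{theorem}\label{th:gen}
We have $D_h=\Os(\eps^2)$. If $|\Hh-E|\le\eps^{1/2}$ on the standard pair $\ell$, then, for each smooth $f$,
$$
\Ex_\ell\big[f\circ\Hh\circ F^{L+1}-f\circ\Hh\circ F^L\big]=t_0\,\mathcal L_hf(E)+\Os(\eps^{7/3})\|f\|,
$$
where $\|f\|$ is the maximum of $|f'|,\dots,|f^{(6)}|$ on $[E-h,E+h]$.
\end{theorem}

\begin{theorem}\label{th:coef}
Let
$$
D^0_h(E)=\frac{9\pi\,\eta^2|\beta|^2|w(E)|^3}{4|M|\sqrt{\Lambda(E)}}\;\omega^{-4}\,\eps(E)^2 .
$$
If $\sigma_0$ and $h$ are small, then $1/2\le D_h/D_h^0\le2$ on $I$. If the critical trajectory of energy $E_0$ is not periodic, then $D_h(E)/D^0_h(E)\to1$ as $(h,E)\to(0,E_0)$.
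\end{theorem}

These results are proved in Sections~\ref{ss:gen} and \ref{ss:coef}.

\subsection{Proof of Theorem~\ref{th:main}}

The initial distribution may be approximated in total variation by mixtures of standard pairs lying on unstable leaves of the exact flow. It is therefore enough to start from one such pair, on which $\Hh=E_0+\Oh(h^2)$.

Successive cutting of the images under $F$ gives increasing partitions $\mathcal F_n$ of the initial curve. Given $\mathcal F_n$, the point $F^nx_0$ is distributed according to a standard pair. Since $F$ expands the curves and $g=\Os(\eps)$, after a transient of $h^{-2}$ iterations the oscillation of $\Hh$ on each pair is $\Os(\eps)$. We discard the transient and let $\mathcal E_n$ be the value of $\Hh$ at the midpoint of the current pair.

For a function $f$, put $f_n=\Ex[f(\Hh(F^{n+L}x_0))\,|\,\mathcal F_n]$. By Theorem~\ref{th:gen}, as long as $\mathcal E_n$ stays inside $I$,
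\begin{equation}\label{eq:mart}
\begin{split}
f_n&=f(\mathcal E_n)+\Os(\eps)\|f\|,\\
\Ex[f_{n+1}-f_n\,|\,\mathcal F_n]&=t_0\,\mathcal L_hf(\mathcal E_n)+\Os(\eps^{7/3})\|f\| .
\end{split}
\end{equation}

Let $E_2$ be the right end of $I$ and define
$$
s(E)=\int_E^{E_2}\frac{dE'}{\Omega D_h},\qquad Y(E)=\frac{s(E)}{s(E_0)},\qquad a(E)=2\omega|\tau'(E)| .
$$
Away from $E_2$, Theorem~\ref{th:coef} shows that the integral is dominated by $E'-E=\Oh(h)$. Thus $a\,\Omega D_h\,s$ lies between positive constants, and it tends to $1$ as $(h,E)\to(0,E_0)$. It follows that the derivatives of $Y$ are $\Os(Y)$, and that $Y=(1+o(1))\exp(-a(E_0)(E-E_0))$ for $E-E_0=\Oh(h)$.

We have $\mathcal L_hY=0$, and (\ref{eq:Th}) says that $T_h=1/(a^2D_h^0)(E_0)$. Hence, for any smooth $\Phi$,
\begin{equation}\label{eq:feller}
\mathcal L_h\big(\Phi\circ Y\big)=D_h\,(Y')^2\,\Phi''(Y)=\frac{\vartheta_h(E)}{T_h}\,Y\,\Phi''(Y),
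\end{equation}
where $c\le\vartheta_h\le C$ away from $E_2$ and $\vartheta_h\to1$ as $(h,E)\to(0,E_0)$.

Fix $K>1$ and stop the process when $Y(\mathcal E_n)$ leaves $(1/K,K)$. In that range $E-E_0=\Oh(h)$. A time of order $T_h$ comprises $\Os(\eps^{-2})$ iterations, so the errors in (\ref{eq:mart}) add up to $\Os(\eps^{1/3})$. We use (\ref{eq:mart}) and (\ref{eq:feller}) with $\Phi(Y)=Y$ and $\Phi(Y)=Y^2$. Up to uniformly vanishing errors, the stopped process is a martingale with vanishing jumps and, in units of $T_h$, with quadratic variation $2\int Y\,dt$. By the diffusion approximation theorem \cite[Chapter 7, Theorem 4.1]{ek}, it converges, together with its exit time, to the stopped solution of $dY=\sqrt{2Y}\,dW$. The probability that this solution exits at $K$ is at most $1/K$.

It remains to follow the process from the time at which $Y\le1/K$. We stop it when $Y\ge1$ or when $\mathcal E_n$ reaches a fixed value between $E_1$ and $E_2$, and we take $\Phi=\sqrt Y$. The modulus of (\ref{eq:feller}) is at least $h^C\eps^2\sqrt Y$, while the error in the second line of (\ref{eq:mart}) is $\Os(\eps^{7/3})\sqrt Y$. Here $\eps$ is taken at the current energy. Therefore $f_n$ is a positive supermartingale, whose mean decreases by at least $c/T_h$ per iteration. By optional stopping, the expected duration of this stage is at most $CK^{-1/2}T_h$, and the probability that $Y$ exceeds $K^{-1/2}$ during it is at most $CK^{-1/4}$.

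Recall that $H-\Hh=\Oh(h^2)$ and that $\Hh$ changes by $\Os(\eps)$ within one iteration of $F$. Letting first $h\to0$ and then $K\to\infty$, we obtain the second assertion. Finally, $\exp(-\lambda y/(1+\lambda t))$ solves $u_t=yu_{yy}$, so that $\Ex\exp(-\lambda Y(t))=\exp(-\lambda/(1+\lambda t))$. Letting $\lambda\to\infty$ gives ${\rm Prob}(Y(t)=0)=\exp(-1/t)$. $\Box$

\section{Technical results}
\label{s:tech}

\subsection{Proof of Theorem~\ref{th:mod}}
\label{ss:mod}

\subsubsection{Numerical solutions in complex time}

For real $z$, let $y(z)=\im t_*(z)-h$ if $z\in\mathcal N$ and $y(z)=(1+c_1)\tau(E)$ otherwise. Start the integrator at a complex point of the entrance, with $|\im t|\le y(z)$ and with the remaining coordinates within $h^2$ of $z$. We compare it with the exact solution $x(\cdot,z)$ at the times $t_n=t+nh$, which lie on a horizontal line.

Let $d_n\ge h$ be the distance from $t_n$ to $\{t_*,\bar t_*\}$, with $d_n=1$ if $z\notin\mathcal N$. Consider the points within $cd_n$ of $x(t_n+s,z)$, with $s=\Oh(h)$ real. There, the force is holomorphic and bounded, and its first and second derivatives are $\Oh(d_n^{-1/2})$ and $\Oh(d_n^{-3/2})$. One step therefore has Lipschitz constant $1+\Oh(hd_n^{-1/2})$ and, because the order is at least two, local error $\Oh(h^3d_n^{-3/2})$. Since
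$$
\sum_nhd_n^{-1/2}=\Oh(1),\qquad \sum_nh^3d_n^{-3/2}=\Oh(h^{3/2}),
$$
induction shows that the numerical solution remains within $\Oh(h^{3/2})$ of the exact one up to the exit.

Thus $\kappa$ is holomorphic and bounded on this domain. By (\ref{eq:bea}), applied at the entrance and at the exit, $\kappa(t+h,z)=\kappa(t,z)+\Os(\eps^4)$. We apply Cauchy's formula, with the $h$-periodic kernel, to a rectangle of width $h$ and half-height $y(z)$. The contributions of the vertical sides cancel, up to an error that is harmless even after multiplication by $e^{\omega y(z)}$. We obtain, for real $t$,
\begin{equation}\label{eq:harm}
\kappa=\kappa_0(z)+2\re\big(\kappa_1(z)e^{-i\omega t}\big)+\Os(\eps^2),\qquad \kappa_1=\Os\big(e^{-\omega y(z)}\big).
\end{equation}
Derivatives are bounded by Cauchy's inequalities. For $z\notin\mathcal N$ we move $\kappa_1$ to the remainder of (\ref{eq:fourier}).

\subsubsection{The mean value}

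As $\psi$ is symplectic, the flow of $\Ht+\kappa=\Ht\circ\psi^k$ is conjugate by $\psi^k$ to the flow of $\Ht$ at the exit. Hence the $h$-flows of $\Ht+\kappa$ and of $\Ht$ both coincide with $\psi$ up to $\Os(\eps^4)$. We also know that $\kappa=\Oh(h^2)$ in $C^2$ on the real domain.

The function $\kappa_0(z)$ Poisson-commutes with $\Ht$, and $\kappa-\kappa_0=\Os(\eps)$. The $h$-flow of $\kappa_0$ is therefore the identity up to $\Os(\eps)$, which gives $d\kappa_0=\Os(\eps)$. We may now use first-order perturbation theory. The two $h$-flows differ by $h$ times the Hamiltonian vector field of the average $\kappa_0$, plus $\Os(\eps^2)$. Hence $d\kappa_0=\Os(\eps^2)$.

For $|b|\ge2r_0$, (\ref{eq:bea}) is valid along the whole passage, so that $\kappa=\Os(\eps^4)$. Integrating in $b$ at fixed energy, we find $\kappa_0=\Os(\eps^2)$. This proves (\ref{eq:fourier}) and shows that $\kappa=\Os(\eps)$.

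\subsubsection{The first harmonic}

Let $z\in\mathcal N$ and $\im t=\im t_*-h$. Put $m(t)=\eta\,\big(w(t-t_*)\big)^{3/2}$, with the branch determined by $V$. By (\ref{eq:bea}), $\kappa$ is the sum of the increments of $H$ plus $\Oh(h^2)$. In a geodesic substep the increment of $H$ is that of $V$. In the $j$-th kick it is $-hb_j\,dV(\dot q)+\Oh(h^2)$.

Fix $A$ large and consider the steps with $d_n\le Ah$. At their stages, $\sigma^2+Q=w(t-t_*)+\Oh(h^{3/2})$ and $dQ(\dot q)=w+\Oh(h)$, while $U$ contributes $\Oh(h^2)$. The increment of $H$ in such a step is therefore
\begin{equation}\label{eq:quad}
m(t_n+h)-m(t_n)-h\sum_jb_j\,m'(t_n+c_jh)
\end{equation}
plus $o(h^{3/2})$. For $d_n>Ah$, both the increment of $H$ and (\ref{eq:quad}) are $\Oh(h^3d_n^{-3/2})$, and they add up to $\Oh(A^{-1/2}h^{3/2})$. Hence $\kappa$ is the sum of (\ref{eq:quad}) over $n\in\Z$, up to $o(h^{3/2})$.

We multiply by $e^{i\omega t}$ and average over a period. The first two terms of (\ref{eq:quad}) cancel and
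$$
\kappa_1=-\bar\beta\int m'(t)\,e^{i\omega t}\,dt+o\big(h^{3/2}e^{-\omega\im t_*}\big),
$$
where the path surrounds the vertical cut above $t_*$. By Hankel's formula, the modulus of the integral is
$$
\frac32\,|\eta|\,|w|^{3/2}\,\frac{2\pi}{|\Gamma(-1/2)|}\,\omega^{-3/2}\,e^{-\omega\im t_*},
$$
and (\ref{eq:kick}) follows.

\subsubsection{Construction of $\Hh$}

Near each point of the box consider $\Ht\circ\psi^k$, with $k$ such that $\psi^k$ takes the point to the exit. Different admissible values of $k$ give functions that agree up to $\Os(\eps^4)$. A fixed partition of unity in $t$ combines them into a single function $H_+$. This function is $H+\Oh(h^2)$ in every $C^k$ norm and, by conjugation, its $h$-flow is $\psi+\Os(\eps^4)$.

Up to $\Os(\eps^4)$, $H_+$ equals $\Ht$ on the exit and for $|b|\ge2r_0$, and it equals $\Ht+\kappa$ on the entrance. The function $\Hh=(1-\chi)\Ht+\chi H_+$ then has all the stated properties. $\Box$

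\subsection{Mixing and response}

Stretched exponential and exponential mixing of three-dimensional Anosov flows have been established in \cite{chernov}, \cite{d98}, \cite{tz}. We need constants that are uniform in $h$, and therefore include a proof. Its cancellation mechanism is that of Dolgopyat \cite{d98}.

\begin{lemma}\label{lem:mix}
Uniformly for $E\in I$ and $h$ small,
$$
|\langle A\,(B^\circ\circ\phi_T)\rangle|\le C\exp(-T^{1/4})\,\|A\|_{C^1}\|B\|_{C^1},\qquad T\ge0 .
$$
\end{lemma}

\begin{proof}
{\em Geometry.} By an {\em arc} we mean a piece of a strong unstable leaf, with its normalized conditional Liouville measure. Images of arcs are arcs and, in an adapted metric, their length increases with time. Two nearby arcs $J_1$, $J_2$ are related by the weak stable holonomy $y\mapsto y^*$, where $y^*$ lies on the strong stable leaf of $\phi_{\Delta(y)}y$. The holonomy has a positive H\"older Jacobian.

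We claim that
\begin{equation}\label{eq:loglip}
|\Delta(y)-\Delta(y')|\le Ce\log(1/e),\qquad e={\rm dist}(y,y')\le1/2 .
\end{equation}
Take a finite family of transversal sections. Up to a Lipschitz function, $\Delta(y)$ is the sum over $j\ge0$ of the differences between the $j$-th return times of $y$ and $y^*$. After $j$ returns, the images of $y$, $y'$ and their partners form a quadrilateral with unstable sides of size $a_j$ and stable sides of size $b_j$. As long as $a_j\le1$, area preservation gives $a_jb_j\le Ce$. In that range, the distortion and graph transform estimates show that the two unstable sides agree, as vectors, up to $\Oh(a_jb_j)$. The $j$-th term thus changes by $\Oh(e)$ for $\Oh(\log(1/e))$ values of $j$. The remaining terms are $\Oh(b_j)$ and add up to $\Oh(e)$. This proves (\ref{eq:loglip}).

The exact flow has no global cross-section, because a periodic orbit and its reverse have opposite real homology classes. By Plante's theorems \cite{plante}, its strong foliations are then minimal and not jointly integrable. So there are two arcs for which $\Delta$ is not constant, and we may take $\Delta>0$. By compactness and continuity there is $l_0$, uniform in $E$ and $h$, such that each arc of length $l_0$ contains disjoint subarcs $J_1$, $J_2$ of length at least $c$ for which $\Delta$ is positive, bounded and has oscillation at least $c$. We may also arrange that $J_1$ and $J_2$ lie in two different prescribed arcs of length $l_0$.

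{\em Laplace transforms.} Let $\|B\|_{C^1}=1$, let $T$ be large and put $N=\lceil T^{1/4}\rceil$. For $\zeta=N/T+i\nu$, $|\nu|\le e^N$, define
$$
u_0=B^\circ,\qquad u_k=\int_0^\infty e^{-\zeta t}\,u_{k-1}\circ\phi_t\,dt,\quad 1\le k\le N .
$$
These functions and their derivatives along the flow are $\Oh(e^NT^N)$. Along strong stable leaves, $u_k$ has Lipschitz constant $C^{k+1}$. For $t\ge0$,
\begin{equation}\label{eq:res}
u_k=e^{-\zeta t}\,u_k\circ\phi_t+\int_0^te^{-\zeta s}\,u_{k-1}\circ\phi_s\,ds .
\end{equation}
Let $r=T^{-C_1N}$, with $C_1$ large, and let $M_k$ be the supremum of $|\Ex_Ju_k|$ over the arcs $J$ of length at least $r$. After a time $t_1=\Oh(N\log T)$ all these arcs are longer than $l_0$. By (\ref{eq:res}), $\Ex_Ju_k$ equals $e^{-\zeta t_1}$ times an average over arcs with lengths in $[l_0,2l_0]$, plus $\Oh(t_1M_{k-1})$.

In each of the latter arcs, cut $J_1$ into pieces $J_i$ of length comparable to $r$ and let $J_i^*\subset J_2$ be their partners, all of length at least $r$. On $J_i$ we replace $\Delta$ and the Jacobian by constants; the choice of $r$ makes the error $\Oh(1)$. Using the stable Lipschitz bound and (\ref{eq:res}), we get
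\begin{equation}\label{eq:partner}
\Ex_{J_i^*}u_k=e^{\zeta\Delta_i}\,\Ex_{J_i}u_k+\Oh(M_{k-1}+C^k).
\end{equation}
The masses $p_i$, $p_i^*$ of $J_i$, $J_i^*$ are comparable.

Suppose first that $|\nu|\ge\nu_0$, where $\nu_0>0$ is fixed. By (\ref{eq:loglip}), crossing an interval of values of $\Delta$ of length $c/|\nu|$ takes an arc of length at least $c/(|\nu|N)$. Hence $|e^{i\nu\Delta}-1|\ge c$ on a part of $J_1$ of measure at least $c/N$. On that part, $|p_i+p_i^*e^{\zeta\Delta_i}|\le(1-c)(p_i+p_i^*)$. Everywhere, $|e^{\zeta\Delta_i}|\le1+CN/T$, and $N/T\ll1/N$. We conclude that
\begin{equation}\label{eq:rec}
M_k\le(1-c/N)M_k+Ct_1M_{k-1}+C^{k+1} .
\end{equation}

For $|\nu|\le\nu_0$, let $M_k'$ be the supremum of $|\Ex_Ju_k-\Ex_{J'}u_k|$. Since $\langle u_k\rangle=0$, we have $M_k\le M_k'+C$. At time $t_1$ we take $J_1$ in the image of $J$ and $J_2$ in the image of $J'$, and match masses $\min(p_i,p_i^*)$ by means of (\ref{eq:partner}). The unmatched parts are mixtures of arcs with equal total mass, at most $1-c$. Therefore
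$$
M_k'\le(1-c)M_k'+C|\zeta|M_k+Ct_1M_{k-1}+C^{k+1},
$$
with $c$ and $C$ independent of $\nu_0$. If $\nu_0$ is small, this gives $M_k\le Ct_1M_{k-1}+C^{k+1}$. Together with (\ref{eq:rec}), we obtain $M_N\le(CN^2\log T)^N$ for all $|\nu|\le e^N$.

{\em Inversion.} The function
$$
t\mapsto(t/T)^{N-1}e^{N(1-t/T)}\,\Ex_J[B^\circ\circ\phi_t],\qquad t\ge0,
$$
extended by zero, is Lipschitz uniformly in $T$. Its Fourier transform is $e^N(N-1)!\,T^{1-N}\Ex_Ju_N$. Convolving with a Jackson kernel of bandwidth $e^N$ and evaluating at $t=T$, we find
$$
|\Ex_J[B^\circ\circ\phi_T]|\le Ce^{-N}+Ce^{2N}N!\,T^{1-N}M_N\le Ce^{-N}.
$$
Up to an error $\Oh(r\|A\|_{C^1})$, $A$ times the Liouville measure is a combination of arcs of length at least $r$ with total weight $\Oh(\|A\|_{C^1})$. The lemma follows.
\end{proof}

The next lemma is a finite-time form of linear response. The use of shadowing in this connection goes back to \cite{d04}.

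\begin{lemma}\label{lem:resp}
Let $\gamma$ be a curve tangent to the unstable cone, of length at most $2$ and bounded in $C^{m+2}$. Let $\rho$ be a $C^m$ density with compact support in its interior. Let $F_{k,s}$, $0\le k<n$, be maps that are bounded in $C^{m+2}$ jointly in the point and in the parameter $s$, with $F_{k,0}=\phi$. There is $p$, depending only on $m$, such that, for $|s|\le cn^{-p}$, the derivatives of order at most $m$ of
$$
\Psi(s)=\int\rho(y)\,G\big(F_{n-1,s}\circ\cdots\circ F_{0,s}(\gamma(y))\big)\,dy
$$
are bounded by $Cn^p\|\rho\|_{C^m}\|G\|_{C^m}$. The corresponding Lipschitz bound ($m=1$) also holds if $\rho$ does not vanish at the ends of $\gamma$.
\end{lemma}

\begin{proof}
Parametrize $\gamma$ by arc length and extend it slightly. Choose small hypersurfaces $\Sigma(x)\ni x$, almost tangent to $E^{cs}$ and smooth in $x$. For each $y$, put $x_k=\phi^k(\gamma(y))$ and consider the boundary value problem
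$$
x_0^s=\gamma(y_s),\qquad x^s_{k+1}=F_{k,s}(x_k^s),\qquad x_n^s\in\Sigma(x_n).
$$
In its linearization at $s=0$, we integrate the component tangent to the image of $\gamma$ backwards from $k=n$. We integrate the component in the pull-back of $T\Sigma(x_n)$ forwards from $k=0$. The first is contracted exponentially and the second grows at most linearly, so the inverse has norm $\Oh(n^2)$ in the maximum norm. By the implicit function theorem there is a solution for $|s|\le cn^{-p}$, and its $s$-derivatives are bounded by powers of $n$.

The same bounds hold for the unit tangents $e_k^s$ to the images of $\gamma$ at $x_k^s$, since their recursion is a contraction on the cone. Differentiation of the end condition yields
$$
\frac{dy_s}{dy}=a(x_n,e_n^0,x_n^s,e_n^s)\prod_{k<n}\frac{|D\phi(x_k)e_k^0|}{|DF_{k,s}(x_k^s)e_k^s|},
$$
where $a$ is smooth and equals $1$ at $s=0$. After increasing $p$, this lies in $[1/2,2]$ and its $s$-derivatives are bounded by powers of $n$. It only remains to differentiate
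$$
\Psi(s)=\int\rho(y_s)\,G(x_n^s)\,\frac{dy_s}{dy}\,dy .
$$
If $\rho$ does not vanish at the ends, the limits of integration move by $\Oh(n^p|s|)$, which does not affect the Lipschitz bound.
\end{proof}

We shall use two consequences. First, the Liouville measure of a level is an integral of smooth densities on smooth curves tangent to the cone, and these may be chosen to depend smoothly on $E$. Hence, for each $m$,
\begin{equation}\label{eq:dE}
\big|\partial_E^m\langle A\,(B\circ\phi^j)\rangle\big|\le C(1+j)^p\|A\|_{C^m}\|B\|_{C^m},\qquad j\ge0 .
\end{equation}
In particular $D_h=\Os(\eps^2)$.

Second, for each standard pair,
\begin{equation}\label{eq:pairmix}
\big|\Ex_\ell[B^\circ\circ\phi^k]\big|\le C\exp(-ck^{1/5})\,\|B\|_{C^1}.
\end{equation}
To see this, average the pair over transversal displacements of size $\delta=\exp(-k^{1/5})$ and smooth its ends on the same scale. By Lemma~\ref{lem:resp}, the expectation changes by $\Oh(k^p\delta)\|B\|_{C^1}$. The new measure has a density with $C^1$ norm $\Oh(\delta^{-5})$, and Lemma~\ref{lem:mix} applies on each level.

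\subsection{Proof of Theorem~\ref{th:gen}}
\label{ss:gen}

We normalize $\|f\|=1$. All the orbits involved stay in $|\Hh-E|<h/2$, and we cut off all functions outside $|\Hh-E|\le h$. Write $F=\phi\circ({\rm id}+\xi)$, where the sum is defined by the exponential map of a fixed smooth metric. Since $F$ and $\phi$ preserve volume,
\begin{equation}\label{eq:xi}
\xi=\Os(\eps),\qquad {\rm div}\,\xi=\Os(\eps^2),\qquad d\Hh(\xi)=g+\Os(\eps^2).
\end{equation}

The compact regions bounded by $\{\Hh=E\}$ and by $\{\Hh+g=E\}=F^{-1}\{\Hh=E\}$ have the same volume. Expanding the second volume in powers of $g$, we obtain
$$
\Omega\langle g\rangle=\tfrac12\big(\Omega\langle g^2\rangle\big)'+\Os(\eps^3).
$$
For $G=f\circ\Hh\circ F-f\circ\Hh=f'g+\frac12f''g^2+\Os(\eps^3)$, this gives
\begin{equation}\label{eq:meanG}
\Omega\langle G\rangle=\tfrac12\big(\Omega\langle g^2\rangle f'\big)'+\Os(\eps^3),\qquad G^\circ=f'g^\circ+\Os(\eps^2).
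\end{equation}
As $\langle G\rangle=\Os(\eps^2)$, the contribution of $\langle G\rangle\circ\Hh$ to $\Ex_\ell[G\circ F^L]$ is $\langle G\rangle(E)+\Os(\eps^{5/2})$. It remains to study $G^\circ$.

{\em The ends of the pair.} Let $\delta=\eps^{1/3}$. We write the density of $\ell$ as $\rho+\rho_1$, where $\rho$ is obtained by cutting off smoothly and monotonically within distance $2\delta$ of the ends, and vanishes within distance $\delta$ of them. Then $\|\rho\|_{C^2}=\Oh(\delta^{-2})$. The part $\rho_1$ has mass $\Oh(\delta)$ and is a mixture of restrictions of $\ell$ to arcs of length at least $\delta$. These become standard after $\Oh(1/h)$ iterations.

For any standard pair and $L/2\le n\le L$, the Lipschitz bound of Lemma~\ref{lem:resp} and (\ref{eq:pairmix}) show that the expectation of $G^\circ\circ F^n$ is $\Os(\eps^2)$. Thus $\rho_1$ contributes $\Os(\delta\eps^2)$.

{\em The smooth part.} The density $\rho$ is a mixture of restrictions of $\ell$ to long subarcs, so (\ref{eq:pairmix}) applies to it. We use Lemma~\ref{lem:resp}, with $m=2$, for the maps $\phi\circ({\rm id}+s\xi/\|\xi\|_{C^4})$. It gives
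\begin{equation}\label{eq:resp}
\int\rho\;G^\circ\circ F^L=\int\rho\;G^\circ\circ\phi^L+\sum_{j=1}^L\int\rho\;B_j\circ\phi^{L-j}+\Os(\eps^3\delta^{-2}),
\end{equation}
where $B_j=d(G^\circ\circ\phi^j)(\xi)$. The first term on the right is $\Oh(\eps^3)$ by (\ref{eq:pairmix}).

For $j>L_1$, we apply Lemma~\ref{lem:resp} again, now perturbing a single step. The $j$-th term equals
$$
\int\rho\;G^\circ\circ\phi^{j-1}\circ F\circ\phi^{L-j}-\int\rho\;G^\circ\circ\phi^L+\Os(\eps^3\delta^{-2}).
$$
Since $F\circ\phi^{L-j}$ maps standard pairs to mixtures of standard pairs, both integrals are $\Oh(\exp(-ch^{-6/5}))$.

For $j\le L_1$, we have $\|B_j\|_{C^1}\le\exp(Ch^{-6})$, whereas the factor in (\ref{eq:pairmix}) for $k=L-j$ is at most $\exp(-ch^{-8})$. We may therefore replace $B_j$ by $\langle B_j\rangle\circ\Hh$. By the divergence theorem, for any function $B$,
$$
\Omega\langle dB(\xi)\rangle=\big(\Omega\langle d\Hh(\xi)\,B\rangle\big)'-\Omega\langle B\,{\rm div}\,\xi\rangle .
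$$
Together with (\ref{eq:dE}), (\ref{eq:xi}) and (\ref{eq:meanG}), this yields
$$
\Omega\langle B_j\rangle=\big(\Omega\langle g^\circ(g^\circ\circ\phi^j)\rangle f'\big)'+\Os(\eps^3).
$$
Adding these terms to (\ref{eq:meanG}) produces $t_0(\Omega D_hf')'$. The errors are $\Os(\eps^3\delta^{-2}+\eps^2\delta+\eps^{5/2})=\Os(\eps^{7/3})$. $\Box$

\subsection{Proof of Theorem~\ref{th:coef}}
\label{ss:coef}

We have $g=\sum_{n<n_0}g_1\circ\phi_{nh}+\Os(\eps^2)$ and $\langle g_1\rangle=\Os(\eps^2)$. By Lemma~\ref{lem:mix}, the correlations at times beyond $\log^5(1/h)$ add up to less than $\eps^2$ times any power of $h$. Hence
$$
D_h=\frac1{2h}\sum_{|nh|\le\log^5(1/h)}\big\langle g_1\,(g_1\circ\phi_{nh})\big\rangle+o(D^0_h).
$$

{\em Terms from a single passage.} Along a passage with $|b|\le2r_0$, the increments of $\chi$ on the entrance add up to $1$. The Liouville measure of the level is $dt\,dS$. By Theorem~\ref{th:mod}, the terms in which both factors belong to the same passage contribute $\Omega^{-1}\int|\kappa_1|^2dS+o(D_h^0)$. Laplace's method at the two points $z_\pm$ gives
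$$
\int|\kappa_1|^2\,dS=\big(1+o(1)\big)\,\frac{9\pi}4\,\eta^2|\beta|^2|w|^3\omega^{-3}\cdot\frac{2\pi}{\omega\sqrt\Lambda}\,\eps^2 .
$$
The contribution is therefore $(1+o(1))D_h^0$.

{\em Terms from different passages.} Let $P$ be the map that takes a passage to the next one. The remaining terms are bounded by
\begin{equation}\label{eq:off}
\frac4\Omega\sum_{j\ge1}\int|\kappa_1|\;|\kappa_1\circ P^j|\,dS+o(D_h^0),
\end{equation}
where only returns before time $\log^5(1/h)$ are counted. By (\ref{eq:kick}) and the scaled form of (\ref{eq:free}), near $z_\pm$
\begin{equation}\label{eq:gauss}
|\kappa_1|\le C\max|\kappa_1|\;\exp\Big(-\frac ch\Big(\frac{(b-b_\pm)^2}\sigma+\sigma(\alpha-\alpha_\pm)^2\Big)\Big).
\end{equation}
The constants here are independent of $\sigma$, as are those in the relation $D_h^0\asymp h\max|\kappa_1|^2$.

The curves on which $b$ and $E$ are constant are, near $z_\pm$, almost pencils of trajectories issuing from a point. Negative curvature of the Jacobi metric implies that the flow expands them exponentially. It also implies that, at a return after time $t$, the new impact parameter $b'$ satisfies
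\begin{equation}\label{eq:jacobi}
|\partial b'/\partial\alpha|\ge c\,e^{ct},
\end{equation}
where $c$ is independent of $\sigma$. Moreover the images of these curves are uniformly transversal to the curves $b'={\rm const}$.

Fix a large time $T_0$ and consider the later returns. Take a piece of one of the curves, of length comparable to $\sqrt h$. At time $t$ its image has length at least $c\sqrt h\,e^{ct}$. Those points of the image that, within one unit of time, make a passage with $b'$ in a given interval of length $\sqrt h$ form subarcs of length $\Oh(\sqrt h)$. There are $\Oh(1)$ such subarcs per unit length. By bounded distortion, they correspond to a fraction $\Oh(e^{-ct}+\sqrt h)$ of the original piece. We sum over the pieces and intervals with the Gaussian weights (\ref{eq:gauss}), and then over $t$. The returns after $T_0$ contribute to (\ref{eq:off}) at most
$$
C(\sigma)\big(e^{-cT_0}+\sqrt h\,\log^5(1/h)\big)D_h^0 .
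$$

For the returns before $T_0$, let $(h,E)\to(0,E_\infty)$. By (\ref{eq:gauss}), a return contributes $o(D_h^0)$ unless the exact flow of energy $E_\infty$ joins one of the points $z_\pm$ to one of the points $z_\pm$. It cannot join $z_+$ and $z_-$: a trajectory equal to its own reverse has a point with $p=0$, and $E_\infty>\max V$. So if the critical trajectory is not periodic, all these contributions are $o(D_h^0)$.

If it is periodic, we use $(b,b')$ as variables of integration for each return. By (\ref{eq:gauss}) and (\ref{eq:jacobi}), the return at time $t$ contributes at most $C\sigma e^{-ct}D_h^0$. The return times are separated by at least $c$, so the total is at most $C\sigma D_h^0$, with $C$ independent of $\sigma$ and $T_0$.

Letting $T_0\to\infty$, we conclude that $\limsup|D_h/D_h^0-1|\le C\sigma$ in all cases, and that the limit is zero in the nonperiodic case. Both assertions follow. $\Box$

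\end{document}
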